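\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{definition}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{problem}[lemma]{Problem}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\vol}{vol}

\begin{document}
\title{\bf On the stability of closed convex surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We solve Cohn-Vossen's stability problem for convex bodies in $\R^3$. If a homeomorphism between two closed convex surfaces of diameter about $1$ changes intrinsic distances by at most $\eps$, then it lies within $C\eps^{1/15}$ of an isometry of $\R^3$. The constant is absolute, and no smoothness or thickness is assumed. Volkov stated a bound with exponent $1/24$ in 1968, but Prosanov reported gaps in the argument and asked for a proof. Our method is to deform the distances from an apex, and to extend the relevant quantities by constants where the deformation degenerates.
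\end{abstract}

\section{Introduction}
Cauchy proved that a convex polyhedron is determined by its faces and the way they are joined, and Alexandrov \cite{A} showed that the intrinsic metric alone determines it. The corresponding theorem for smooth surfaces is due to Cohn-Vossen and Herglotz. Pogorelov \cite{Po} removed all regularity assumptions. In this paper we study how much a convex surface can move when its metric changes a little.

Let $K\subset\R^3$ be a convex body, that is, a compact convex set with interior points. Let $d$ be the path metric of $S=\partial K$. We write $K',S',d'$ for a second body. A homeomorphism $f:S\to S'$ is called an \emph{$\eps$-isometry} if
\[
|d'(f(x),f(y))-d(x,y)|\le\eps\qquad\text{for all }x,y\in S.
\]

\begin{theorem}\label{pog}\textbf{(Pogorelov)}
Every isometry $f:S\to S'$ extends to an isometry of $\R^3$.
\end{theorem}

The quantitative question goes back to Cohn-Vossen \cite{CV}. We use the formulation of Prosanov \cite[Section 1.1]{Pr}.

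\begin{problem}\label{prob}\textbf{(Cohn-Vossen)}
Does every $\eps$-isometry $S\to S'$ extend to a $Cs(\eps)$-isometry $K\to K'$, where $s$ is a continuous function with $s(0)=0$, and $C$ depends only on the global geometry of $S$, such as its diameter?
\end{problem}

Volkov \cite{V} claimed a positive answer with $s(\eps)=\eps^{1/24}$, by deforming polyhedra through cone-manifolds. Prosanov \cite{Pr} used Volkov's ideas to prove a rigidity theorem for Fuchsian manifolds. He reports that he could not reconstruct important steps of \cite{V} and that his own methods do not resolve Problem \ref{prob}, and he lists a proof among the open directions. We give a complete proof which is independent of \cite{V} and of Theorem \ref{pog}. It raises the exponent to $1/15$, and it produces an ambient isometry close to $f$.

One step of our proof resembles the work of Ge and Jiang \cite{GJ} on inversive distance circle packings, which builds on Bobenko, Pinkall and Springborn \cite{BPS} and Luo \cite{L}. They deform the radii of a packing and do not stop when triangles degenerate. They extend the angles by constants, and the monotonicity of curvature survives on the larger domain. We also extend by constants, but use none of their theorems. Our radii are the distances from an apex to the points of a surface. Comparing such distance functions is an old idea of Pogorelov, Sen'kin and Volkov, and the rotation field used below is a finite version of the classical one for infinitesimal bendings.

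Section \ref{s2} states the results and normalizes the surfaces. The proof then has three parts. In Section \ref{s3} we replace $f$ by a diffeomorphism of small strain. In Section \ref{s4} we carry out the extended deformation and compare chords. In Section \ref{s5} we construct the ambient isometry. Section \ref{s6} discusses the best exponent, which we do not determine.

\section{Almost isometric convex surfaces}\label{s2}
The following is our main result.

\begin{theorem}\label{main}
There is an absolute constant $C$ with the following property. Let $D$ be the intrinsic diameter of $S$, and let $f:S\to S'$ be an $\eps$-isometry with $0\le\eps\le D$. Then there is an isometry $g$ of $\R^3$ such that
\[
|f(x)-g(x)|\le CD^{14/15}\eps^{1/15}\qquad\text{for all }x\in S.
\]
\end{theorem}

The case $\eps=0$ is Theorem \ref{pog}.

\begin{corollary}
Under the same assumptions, $f$ extends to a $CD^{14/15}\eps^{1/15}$-isometry $K\to K'$, with $C$ absolute. Thus Problem \ref{prob} has a positive answer.
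\end{corollary}
\begin{proof}
Let $\lambda$ be the bound in Theorem \ref{main}. The Hausdorff distance between $g(K)$ and $K'$ is at most $\lambda$, so there are interior points $p\in K$ and $p'\in K'$ with $|p'-g(p)|\le2\lambda$. The map $(1-t)p+tx\mapsto(1-t)p'+tf(x)$, where $x\in S$ and $0\le t\le1$, is a homeomorphism within $2\lambda$ of $g$.
\end{proof}

To prove Theorem \ref{main}, we may assume that $D=1$ and that $\eps>0$ is below an absolute constant. Set
\[
\delta=\eps^{1/15},\qquad \Lambda=\log(1/\eps).
\]
The symbols $\lesssim$, $\asymp$ and $O(\cdot)$ involve absolute constants only, and $B(x,\rho)$ is an open intrinsic ball. We use four classical facts.
\begin{itemize}
\item[(F1)] (Busemann--Feller) A path which joins $x,y\in S$ and avoids the interior of $K$ has length at least $d(x,y)$.
\item[(F2)] (John) After a translation, $\mathcal E\subset K\subset3\mathcal E$ for a centered ellipsoid $\mathcal E$. We denote its semi-axes by $a_1\ge a_2\ge a_3$. If $D\asymp1$, then $a_1\asymp1$, $\area S\asymp a_2$ and $\vol K\asymp a_2a_3$.
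\item[(F3)] (Bishop--Gromov) If $S$ is smooth and $J\,dt\,d\gamma$ is its area element in geodesic polar coordinates, then $J/t$ is nonincreasing up to the cut locus. Hence $\area B(x,\rho)\le\pi\rho^2$, and for $\lambda\ge1$ a ball of radius $\lambda\rho$ contains $O(\lambda^2)$ disjoint balls of radius $\rho$.
\item[(F4)] If $S$ is smooth, the integral of its mean curvature over a ball of radius $\rho$ is $O(\rho)$. This is the monotonicity of mean width, applied to the intersection of $K$ with a Euclidean ball.
\end{itemize}

We call the pair $S,S'$ \emph{normalized} if both surfaces are smooth, have diameter in $[1/2,2]$ and area $\gtrsim\delta$, and have Gaussian curvature $0<\mathcal K\lesssim\eps^{-4}$.

\begin{lemma}\label{reduce}
It suffices to prove Theorem \ref{main} for normalized pairs.
\end{lemma}
\begin{proof}
Suppose first that one surface, say $S$, has area at most $\delta$. Then $K$ lies in a cylinder of radius $O(\delta)$ with axial coordinate $x_1$. Going around $K$ on this cylinder and using (F1), we get
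\[
d(x,y)=|x_1(x)-x_1(y)|+O(\delta).
\]
So $S$, and hence $S'$, is covered by $O(1/\delta)$ balls of radius $O(\delta)$. Thus $\area S'\lesssim\delta$, and the same description applies to $S'$. It follows that $x_1'\circ f=\pm x_1+\mathrm{const}+O(\delta)$, which proves the theorem in this case.

Now let both areas exceed $\delta$. We modify $K$ as follows, and $K'$ in the same way. If $a_3<\eps$, stretch $K$ along the third axis until $a_3=\eps$. Before and after stretching, intrinsic distances are within $O(\eps)$ of those in the doubled projection of $K$ along this axis. Indeed, a shortest path in the double consists of at most two segments, and each segment lifts to a convex arc of height $O(\eps)$.

The body now contains the ball of radius $\eps$ about the origin. Choose a smooth body $K_1\supset K$ of positive curvature within distance $\eps^2$ of $K$, and let $K_2$ be its $\eps^2$-neighborhood. Then $K\subset K_2\subset(1+2\eps)K$, and $\partial K_2$ has curvature in $(0,\eps^{-4}]$. Radial projection onto $\partial K_2$ moves points by $O(\eps)$. By (F1), applied to both inclusions, it changes intrinsic distances by $O(\eps)$. Finally, replace $\eps$ by a constant multiple.
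\end{proof}

From now on the pair is normalized, and $n,n'$ are the outer unit normals. The core of the paper is the following comparison of chords.

\begin{theorem}\label{chord}
For all $o,x\in S$,
\[
|f(x)-f(o)|^2\le|x-o|^2+C\delta\big(\ip{o-x}{n(o)}+\delta\big).
\]
\end{theorem}

\section{Deform the map to a diffeomorphism}\label{s3}
Let $X:S\to\R^3$ be the position vector. Given a diffeomorphism $\Phi:S\to S'$, define $R:S\to O(3)$ as follows. On $T_{\Phi(x)}S'$, the map $R(x)$ is the inverse of the orthogonal factor in the polar decomposition of $d\Phi_x$. On the normal line, $R(x)n'=-n$. Geometrically, $R(x)$ places a copy of $K'$ so that it touches $K$ at $x$ from the outside. Put
\[
\vt=dX-R\,d\Phi,\qquad W=\mathcal S+R\,\mathcal S'R^{-1},
\]
where $\mathcal S,\mathcal S'\ge0$ are the shape operators at $x$ and $\Phi(x)$. The form $\vt$ measures the strain of $\Phi$. We write $\nabla d\Phi$ for the intrinsic second derivative. The aim of this section is the following.

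\begin{proposition}\label{map}
There are a diffeomorphism $\Phi:S\to S'$, a Lipschitz function $\chi:S\to[0,1]$ with support $G$, and a number $\iota\asymp\Lambda^3\eps\delta^{-2}$ with these properties.
\begin{description}
\item[(1)] $d'(\Phi,f)\le\iota$. The set $\{\chi<1\}$ is covered by $O(\Lambda)$ balls of radius $\iota$, and its components have diameter at most $\iota$.
\item[(2)] $|\vt|\le1/2$ on $G$, and
\[
\int_G|\nabla d\Phi|\lesssim\Lambda\eps^{1/3},\qquad
\int_G|\vt|\lesssim\Lambda\eps^{2/3},\qquad
\int_G|\vt|\,(|W|+|\nabla d\Phi|)\lesssim\Lambda\eps^{1/2}.
\]
\item[(3)] $\int_S|\nabla\chi|\lesssim\iota$ and $\int_S|\nabla\chi|\,(|W|+|\nabla d\Phi|)\lesssim\Lambda^2/\delta$.
\end{description}
\end{proposition}

We need two lemmas. Both apply to $S'$ as well as to $S$.

\begin{lemma}\label{disc}
There is $L\asymp1/\delta$ such that every Jordan curve in $B(x,\rho)$ bounds a disc contained in $B(x,L\rho)$. If $L\rho\le1/10$, then $B(x,\rho)$ lies in a smooth closed disc contained in $B(x,L\rho)$.
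\end{lemma}
\begin{proof}
Let $D_1,D_2$ be the two discs bounded by the curve. Suppose each $D_i$ contains a point $y_i$ with $l_i=d(x,y_i)\ge l\ge10\rho$. A shortest path from $y_1$ to a point of $D_2$ crosses the curve at a time in $(l_1-\rho,l_1+\rho)$. Its part between the times $l_1-2\rho$ and $l_1-\rho$ therefore lies in $B(x,4\rho)$. By (F3),
\[
\area D_2\lesssim\frac{\area B(x,4\rho)}{\rho\, l_1}\lesssim\frac\rho l.
\]
The same holds for $D_1$, so $\delta\lesssim\rho/l$. This proves the first statement.

For the second, take a smooth connected compact domain between $B(x,\rho)$ and $B(x,2\rho)$, and enlarge $L$ by a constant factor. Each boundary circle bounds a disc in $B(x,L\rho)$. One of these discs contains the domain, since otherwise $S\subset B(x,L\rho)$.
\end{proof}

Put $\theta_0=1/(C_0\Lambda)$, where $C_0$ is a large absolute constant. The implied constants in the next lemma, and in Steps 2 and 3 below, do not depend on $C_0$.

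\begin{lemma}\label{chart}
Let $\Omega\supset B(x,\rho)$ be a smooth closed disc of total curvature at most $\theta$, where $\eps\le\theta\le\theta_0$. Then there is a conformal chart $\phi$ with $\phi(x)=0$, which maps a domain between $B(x,\rho/2)$ and $B(x,\rho)$ onto the disc of radius $\rho/2$. Its conformal factor $e^{-U}$ satisfies
\[
0\le U\lesssim\Lambda\theta,\qquad |\nabla d\phi|\lesssim|\nabla U|,\qquad \int_\Omega|\nabla U|^2\lesssim\Lambda\theta^2.
\]
\end{lemma}
\begin{proof}
Solve $-\Delta U=\mathcal K$ in $\Omega$ with $U=0$ on $\partial\Omega$. We bound $U$ by Talenti's level set argument \cite{T}. The isoperimetric inequality \cite{H} states that a disc of nonnegative curvature and total curvature at most $\theta$ satisfies $(\text{perimeter})^2\ge2(2\pi-\theta)\area$. By filling holes, this holds for all smooth subdomains of $\Omega$. So $m(u)=\area\{U>u\}$ satisfies, for almost all $u\in(0,\max U)$,
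\[
m\lesssim\int_{U=u}|\nabla U|\int_{U=u}|\nabla U|^{-1}
=(-m')\int_{U>u}\mathcal K\lesssim(-m')\min(\theta,\eps^{-4}m).
\]
Hence $\max U\lesssim\int_0^{\area\Omega}\min(\theta,\eps^{-4}m)\,dm/m\lesssim\Lambda\theta$, and $\int|\nabla U|^2=\int U\mathcal K\lesssim\Lambda\theta^2$.

Multiplying the metric by $e^{-2U}$ makes $\Omega$ flat. Let $\phi$ be the developing map. For large $C_0$, the flat distance from $x$ to the complement of $B(x,\rho)$ exceeds $\rho/2$. So the flat exponential map at $x$ is defined on the disc of radius $\rho/2$ and inverts $\phi$ there. The Levi-Civita connections of the two metrics differ by $O(|\nabla U|)$, which bounds $\nabla d\phi$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{map}]
There are five steps.

\emph{Step 1: the local scale.} Let $\mu$ be the sum of the curvature measure of $S$ and the pullback by $f$ of that of $S'$. Its total mass is $8\pi$. Put $M=10^4$. Let $\eta(x)$ be the largest $\rho\le1/(10LM)$ such that
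\begin{equation}\label{scale}
\rho\,\mu(B(x,M\rho))\le\eps,\qquad \mu(B(x,LM\rho))\le\theta_0.
\end{equation}
The function $\eta$ is $1/M$-Lipschitz. Set $\eta_0=\eps/\theta_0$ and $\varrho=2LM\eta_0\asymp\Lambda\eps/\delta$. If $\eta(x)<\eta_0$, then $\mu(B(x,\varrho/2))>\theta_0$. Taking a maximal disjoint family of such balls, we find that $\{\eta<\eta_0\}$ is covered by $N\lesssim\Lambda$ balls $B(z_i,\varrho)$ with $\eta(z_i)<\eta_0$.

By Vitali's lemma, cover $\{\eta\ge\eta_0\}$ by balls $B_j=B(x_j,\eta_j)$, with $\eta_j=\eta(x_j)\ge\eta_0$, such that the balls $\frac15B_j$ are disjoint. If $3B_j$ meets $3B_k$, then $\eta_j\asymp\eta_k$. By (F3), each $j$ has $O(1)$ such neighbors $k$. We claim that
\begin{equation}\label{count}
\#\{j:\rho\le\eta_j<2\rho\}\lesssim\min\big(\rho^{-2},\ \rho/\eps+\Lambda\delta^{-2}\big).
\end{equation}
The first bound is (F3). For the second, note that $2\eta_j$ fails one of the conditions defining $\eta$. The balls $B(x_j,4M\rho)$ have overlap $O(1)$, so the first condition in \eqref{scale} fails for $O(\rho/\eps)$ indices. The balls $B(x_j,4LM\rho)$ have overlap $O(L^2)$, so the second fails for $O(L^2/\theta_0)$ indices. If $2\eta_j>1/(10LM)$, then $\rho^{-2}\lesssim\delta^{-2}$. This proves \eqref{count}. Summing over the $O(\Lambda)$ dyadic scales gives
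\begin{equation}\label{sums}
\#\{j\}\lesssim\eps^{-2/3},\qquad \sum_j\eta_j\lesssim\eps^{-1/3},\qquad
\#\{j:\eta_j\le\rho\}\lesssim\rho/\eps+\Lambda^2\delta^{-2}.
\end{equation}

\emph{Step 2: matching charts.} By \eqref{scale} and Lemma \ref{disc}, the ball $B(x_j,M\eta_j)$ lies in a disc of curvature at most $\theta_0$. A round disc in the chart of Lemma \ref{chart} gives a smooth disc $\Omega$ with
\[
B(x_j,M\eta_j/3)\subset\Omega\subset B(x_j,M\eta_j),\qquad \mu(\Omega)\le\eps/\eta_j.
\]
The topological disc $f(\Omega)$ contains a smooth disc which contains $B(f(x_j),M\eta_j/4)$. Apply Lemma \ref{chart} again, on both surfaces, with $\theta=\eps/\eta_j$. We obtain charts $\phi_j,\phi_j'$ onto discs of radius $M\eta_j/8$. Put
\[
\kappa_j=\Lambda\eps/\eta_j\le1/C_0.
\]
On the balls of radius $100\eta_j$, these charts preserve distances up to a factor $1+O(\kappa_j)$. By the Cauchy--Schwarz inequality, $|\nabla d\phi_j|$ and $|\nabla d\phi_j'|$ have integrals $O(\Lambda\eps)$ there.

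The map $\phi_j'f\phi_j^{-1}$ changes distances in the disc of radius $50\eta_j$ by $O(\kappa_j\eta_j)$. The coordinates of a point are affine functions of its squared distances from $(0,0)$, $(\eta_j,0)$ and $(0,\eta_j)$. Hence this map is within $O(\kappa_j\eta_j)$ of a plane isometry. Absorbing this isometry in $\phi_j'$, we get
\begin{equation}\label{match}
\phi_j'\circ f=\phi_j+O(\kappa_j\eta_j)\qquad\text{on }50B_j.
\end{equation}

\emph{Step 3: gluing.} Let $\chi_k\ge0$ be a fixed smooth bump function of $\phi_k/\eta_k$, equal to $1$ on $2B_k$ and supported in $3B_k$. For $x\in\bigcup2B_j$, define $\Phi(x)$ as the solution $y$ near $f(x)$ of
\begin{equation}\label{glue}
\sum_k\chi_k(x)\,(d\phi_k')_y^{-1}\big(\phi_k'(y)-\phi_k(x)\big)=0\quad\text{in }T_yS'.
\end{equation}
To solve this on $2B_j$, use the coordinates $u=\phi_j(x)/\eta_j$ and $v=\phi_j'(y)/\eta_j$, and rescale the neighboring charts by the same factor. The transition maps from $j$ to a neighbor $k$ are holomorphic or antiholomorphic, with derivative of modulus $1+O(\kappa_j)$. Interior estimates for the logarithm of the derivative show that they are $O(\kappa_j)$-close in $C^3$ to isometries on the disc of radius $5$. By \eqref{match}, the same isometry serves for both surfaces. So \eqref{glue} takes the form $v-u=F(u,v)$ with $\|F\|_{C^2}\lesssim\kappa_j$. For large $C_0$ it has a unique solution $v(u)$, which is smooth and $O(\kappa_j)$-close to the identity in $C^2$. Equation \eqref{glue} does not depend on $j$, so these solutions agree. We obtain
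\begin{equation}\label{local}
d'(\Phi,f)\lesssim\Lambda\eps\ \text{ and }\ |\vt|\lesssim\kappa_j\ \text{ on }2B_j,\qquad
\int_{2B_j}|\nabla d\Phi|\lesssim\Lambda\eps.
\end{equation}
If $x\in B_j$ and $\Phi(x')=\Phi(x)$, then $d(x,x')\lesssim\kappa_j\eta_j$. Hence $x'\in2B_j$ and $x'=x$. Thus $\Phi$ embeds $\bigcup B_j$ in $S'$.

\emph{Step 4: the remaining discs.} Choose a smooth open set $V\supset\bigcup B(z_i,\varrho)$ with closure in $\bigcup B(z_i,2\varrho)$. Each circle of $\partial V$ lies in some $B(z_i,5N\varrho)$, and so bounds a disc in $B(z_i,5LN\varrho)$. These small discs are nested or disjoint. Remove their interiors from $S$, and call the rest $G$. The interior of $G$ is connected, misses $\partial V$, and is too large to lie in $V$. Hence $G\cap V=\emptyset$ and $G\subset\bigcup B_j$.

By the smooth Schoenflies theorem, $\Phi|_G$ extends to a diffeomorphism $\Phi:S\to S'$. By Lemma \ref{disc}, the image of each circle of $\partial G$ bounds a disc of diameter $O(LN\varrho)$. This disc cannot contain $\Phi(G)$, so it is the image of the removed disc. Hence $d'(\Phi,f)\lesssim L\Lambda\varrho$ everywhere. Put
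\[
\chi=\min\big(1,\ d(\cdot,S\setminus G)/\varrho\big),
\]
with $\chi=1$ if $G=S$. The set $\{\chi<1\}$ is covered by $N$ balls of radius $6LN\varrho$. So (1) holds with $\iota\asymp L\Lambda^2\varrho$.

\emph{Step 5: the integrals.} The first two integrals in (2) are bounded by \eqref{sums} and \eqref{local}. Put $m_j=\int_{B_j\cap G}(|W|+|\nabla d\Phi|)$. By (F4) on both surfaces and \eqref{local}, we have $m_j\lesssim\eta_j$ and $\sum m_j\lesssim1$. Therefore
\[
\sum_j\kappa_jm_j\lesssim\Lambda\eps\,\#\{j:\eta_j\le\eps^{1/2}\}+\Lambda\eps^{1/2}\sum_jm_j\lesssim\Lambda\eps^{1/2},
\]
which completes (2).

Finally, $|\nabla\chi|\le1/\varrho$, and $\nabla\chi$ vanishes outside $G\cap\bigcup B(z_i,3\varrho)$. This set has area $O(N\varrho^2)$, and $|W|$ has integral $O(N\varrho)$ on it. It meets only balls $B_j$ with $\eta_j\lesssim\varrho$. By \eqref{sums} and \eqref{local}, $|\nabla d\Phi|$ has integral $O(\Lambda\varrho+\Lambda^3\eps\delta^{-2})$ on it. This gives (3).
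\end{proof}

\section{Deform the radii along a normal ray}\label{s4}
Fix $o\in S$ and put
\[
e=n(o),\qquad z=\ip{o-X}{e}\ge0,\qquad r=|\Phi-\Phi(o)|.
\]
We move an apex $A_t=o+te$, $t\ge0$, out of $K$. All the radii $|X-A_t|$ increase with $t$. Let $T(x)$ be the time at which the radius of $x$ reaches $r(x)$. If $r(x)\le|x-o|$, there is no triangle $oA_tx$ with this radius and $t>0$, and we extend $T$ by the constant $0$. Thus $T\ge0$ is the continuous function given by
\begin{equation}\label{T}
T^2+2zT=\max\big(r^2-|X-o|^2,\ 0\big).
\end{equation}
It is smooth where it is positive, and $T(o)=0$. We shall prove that $T\le4\delta$.

On $\{T>0\}$, define
\[
q=A_T-X,\qquad y=R(\Phi(o)-\Phi),\qquad b=y-q,\qquad Q=|b|^2,\qquad s=\ip qe=T+z.
\]
Here $b$ is the vector from the apex of $K$ to the apex of the touching copy of $K'$. Since $|y|=|q|=r$, we have $\ip by=Q/2$. Since $K'$ is convex, $\ip yn\ge0$.

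The form that we integrate is singular where the two apexes meet. The next lemma shows that this happens only where $T$ is very small. We can therefore cut the form off and extend it by zero over all degenerate positions.

\begin{lemma}\label{clear}
If $T(x)\ge\delta/2$, then $|b(x)|\ge T(x)/2$.
\end{lemma}
\begin{proof}
Suppose $|b|<T/2$. Then $x+y=A_T+b$ lies strictly on the outer side of the tangent plane at $o$. So the segment from $x$ to $x+y$ meets this plane at a point $P=x+(1-\lambda)y$ with $0<\lambda\le1$. The segment $xP$ avoids the interior of $K$ because $\ip yn\ge0$. The segment $Po$ avoids it because it lies in a tangent plane. By (F1) and Proposition \ref{map}(1),
\[
r-O(\iota)\le d(x,o)\le(1-\lambda)r+|P-o|.
\]
Hence $|P-o|^2\ge\lambda^2r^2-O(\iota)$. On the other hand,
\[
|P-o|^2+T^2=|P-A_T|^2=|b-\lambda y|^2=(1-\lambda)Q+\lambda^2r^2.
\]
So $Q\ge T^2-O(\iota)$. This is a contradiction, since $\iota/\delta^2\to0$ as $\eps\to0$.
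\end{proof}

Define a vector valued $1$-form $\omega$ by $dR\,R^{-1}v=\omega\times v$. In scalar and cross products of vector valued forms, the coefficients are multiplied by the wedge product. In particular $\omega\times dX=dX\times\omega$. Put $\Xi=\frac12\omega\times\omega$. Then $d\omega=\Xi$, and $\ip u\omega\wedge\ip v\omega=\ip{u\times v}\Xi$ for all vectors $u,v$.

Differentiating $Rn'=-n$ gives $\omega\times n=dn+R\,dn'$. The normal part of $\omega$ is the covariant derivative of the tangential part of $R$. So on $G$,
\begin{equation}\label{omega}
\omega=n\times W\,dX+\ip n\omega\, n+O(|\vt||W|),\qquad |\omega|\lesssim|W|+|\nabla d\Phi|.
\end{equation}
Differentiating the definitions of $\vt$ and $b$, and the identity $|y|^2=|q|^2$, gives
\begin{equation}\label{diff}
d\vt=-\omega\times(dX-\vt),\qquad db=\omega\times y+\vt-e\,dT,\qquad s\,dT=-\ip b{dX}+\ip y\vt.
\end{equation}

\begin{lemma}\label{closed}
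Let $b\ne0$ and $y$ be any smooth vector functions with $\ip by=Q/2$, where $Q=|b|^2$. Write $db=\omega\times y+\zeta$. Then the form $\alpha=\ip b\omega/Q$ satisfies
\[
d\alpha=\frac{\ip\zeta\omega-2\ip b\zeta\wedge\alpha}{Q}.
\]
\end{lemma}
\begin{proof}
Since $\ip{\omega\times y}\omega=-2\ip y\Xi$, we have
\[
d\ip b\omega=\ip{b-2y}\Xi+\ip\zeta\omega.
\]
Also $dQ=2\ip{y\times b}\omega+2\ip b\zeta$ and $2(y\times b)\times b=Q(b-2y)$. Hence
\[
dQ\wedge\ip b\omega=Q\ip{b-2y}\Xi+2\ip b\zeta\wedge\ip b\omega.
\]
The terms containing $\Xi$ cancel in $d\alpha$.
\end{proof}

This cancellation removes all terms which are quadratic in the shape operators. Up to errors caused by the strain, we shall be left with the density
\[
E=\frac{\ip{W(n\times b)}{n\times b}}{Q}\ \ge0.
\]
Its sign plays the role that the monotonicity of curvature plays in \cite{GJ}.

Put $h=\frac14\max T$, so that $h\lesssim1$. In the next two propositions we assume that $h\ge\delta$. If $T(x)\ge h$ and $d(x,x')\lesssim\iota$, then $X$, $z$ and $r$ differ by $O(\iota)$ at the two points. So \eqref{T} gives
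\begin{equation}\label{osc}
|T(x)-T(x')|\lesssim\iota/h.
\end{equation}
Let $\mathcal G=\{T\ge2h\}\cap\{\chi=1\}$.

\begin{proposition}\label{upper}
$\displaystyle\int_{\mathcal G}E\,dA\lesssim\Lambda\eps^{1/2}/h$.
\end{proposition}
\begin{proof}
We first work on $G\cap\{T\ge h\}$, where $s\ge h$ and $|b|\ge T/2\ge h/2$. Write $\mathcal N=|W|+|\nabla d\Phi|$. We use the identity
\[
\ip{u\times v}{dX\times\omega}=\ip u{dX}\wedge\ip v\omega-\ip v{dX}\wedge\ip u\omega.
\]
Apply Lemma \ref{closed} with $\zeta=\vt-e\,dT$, and use $ds=dT-\ip e{dX}$. In the term $-s\,dT\wedge\ip e\omega/Q$, substitute the last formula of \eqref{diff}. The result is
\begin{equation}\label{dsa}
d(s\alpha)=\Big(1+\frac{2s\ip be}Q\Big)dT\wedge\alpha
+\frac{\ip{b\times e}{dX\times\omega}}Q+O\Big(\frac{|\vt|\mathcal N}{h^2}\Big).
\end{equation}
In an orthonormal tangent frame one checks that $-\ip b{dX}\wedge\ip b{n\times W\,dX}=QE\,dA$. So \eqref{omega} and \eqref{diff} give
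\begin{equation}\label{dTa}
s\,dT\wedge\alpha=E\,dA+\frac{\ip bn\,\ip{n\times b}{dX\times\omega}}Q+O\Big(\frac{|\vt|\mathcal N}{h}\Big).
\end{equation}

Let $\psi(t)=\max(t/h-1,0)^5$. With $\psi$ and $\psi'$ evaluated at $T$, put
\[
\Psi=\psi'+\frac\psi s+\frac{2\psi\ip be}Q,\qquad
\sigma=\frac{\Psi\ip bn\,n\times b+\psi\,b\times e}Q,\qquad
\beta=\psi s\alpha+\ip\sigma\vt.
\]
We extend all three by zero on $\{T\le h\}$. By Lemma \ref{clear}, $\beta$ is then a $C^1$ form on the whole of $S$. Since $\psi'\ge5\psi/T$ and $2/|b|\le4/T$, we have
\begin{equation}\label{Psi}
\Psi\ge\psi'/5\ge0,\qquad \Psi\ge1/h\quad\text{on }\{T\ge2h\}.
\end{equation}
By \eqref{dsa}, \eqref{dTa} and the first formula of \eqref{diff},
\[
d(\psi s\alpha)=\Psi E\,dA-\ip\sigma{d\vt}+O(h^{-2}|\vt|\mathcal N).
\]
As a function of $(T,s,b,n)$, the vector $\sigma$ is $O(1/h)$ and has first derivatives $O(h^{-2})$. By \eqref{diff}, the differentials of these four variables are $O(\mathcal N+1/h)$. Hence on $G$,
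\[
d\beta=\Psi E\,dA+O\big(h^{-2}|\vt|\mathcal N+h^{-3}|\vt|\big).
\]
Apply Stokes' theorem to $\chi\beta$. By Proposition \ref{map}(2) and $\eps^{1/6}\le h$,
\begin{equation}\label{stokes}
\int_S\chi\Psi E\,dA\lesssim h^{-2}\Lambda\eps^{1/2}+\Big|\int_Sd\chi\wedge\beta\Big|.
\end{equation}

It remains to bound the last term. Let $\mathcal C$ be a component of $\{\chi<1\}$ which contains a point $x_*$ with $T(x_*)>h$. On the other components $\beta$ vanishes. We freeze everything except $R$, and put
\[
y_*=R\big(\Phi(o)-\Phi(x_*)\big),\qquad b_*=y_*-q(x_*),\qquad
\beta_*=(\psi s)(x_*)\,\frac{\ip{b_*}\omega}{|b_*|^2}.
\]
By \eqref{osc} and Lemma \ref{clear}, we have $|b-b_*|\lesssim\iota/h$ and $|b|,|b_*|\gtrsim h$ on the closure of $\mathcal C$. Since $db_*=\omega\times y_*$, Lemma \ref{closed} shows that $\beta_*$ is closed there. As $1-\chi$ vanishes on $\partial\mathcal C$, it follows that $\int_{\mathcal C}d\chi\wedge\beta_*=0$. On $\mathcal C\cap G$,
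\[
|\beta-\beta_*|\lesssim\iota h^{-3}\mathcal N+1/h.
\]
Summing over the components and using Proposition \ref{map}(3), we get
\[
\Big|\int_Sd\chi\wedge\beta\Big|\lesssim\Lambda^5\eps\,\delta^{-3}h^{-3}\lesssim h^{-2}\eps^{1/2}.
\]
The proposition follows from \eqref{Psi} and \eqref{stokes}.
\end{proof}

Next we use the fact that the level curves of $T$ must turn. This bounds the same integral from below.

\begin{proposition}\label{lower}
$\displaystyle h^6\lesssim\int_{\mathcal G}E\,dA+\Lambda\eps^{1/2}+h^2\Lambda\eps^{1/3}$.
\end{proposition}
\begin{proof}
Call $t\in(2h,4h)$ \emph{good} if it is a regular value of $T$ and the curve $\Gamma_t=\{T=t\}$ lies in $\mathcal G$. By Sard's theorem, Proposition \ref{map}(1) and \eqref{osc}, the other values have measure $O(\Lambda\iota/h)$, which is less than $h/4$.

Let $t$ be good. Let $\tau$ be a unit tangent vector of $\Gamma_t$, and put $\nu=\nabla T/|\nabla T|$ and $w=\ip{W\tau}\tau$. By \eqref{diff}, $n\times b=\pm s|\nabla T|\tau+O(|\vt|)$. Since $W\ge0$, $s\ge h$ and $Q\lesssim1$, we obtain
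\begin{equation}\label{w}
h^2|\nabla T|^2w\lesssim E+|\vt||W|,\qquad |\nabla T|\lesssim1/h.
\end{equation}
The function $v=r^2-|X-A_t|^2$ vanishes on $\Gamma_t$, where $\nabla v=2s\nabla T$. Its Hessian is given by
\begin{align*}
\tfrac12\nabla^2v(\tau,\tau)={}&|d\Phi(\tau)|^2-1+\ip{X-A_t}n\,\ip{\mathcal S\tau}\tau\\
&+\big\langle\Phi-\Phi(o),\ \nabla d\Phi(\tau,\tau)-\ip{\mathcal S'd\Phi(\tau)}{d\Phi(\tau)}\,n'\big\rangle.
\end{align*}
Both summands of $W$ are nonnegative, and $R\,d\Phi(\tau)=\tau-\vt(\tau)$. So the geodesic curvature $k_g$ of $\Gamma_t$ satisfies
\begin{equation}\label{kg}
|k_g|\lesssim\frac{w+\mathcal R}{h|\nabla T|},\qquad\text{where }\ \mathcal R=|\vt|+|\vt||W|+|\nabla d\Phi|.
\end{equation}
The normal curvature of $\Gamma_t$ is at most $w$.

For a unit vector $\xi$, put $m_\xi(t)=\max_{\Gamma_t}\ip X\xi$. The function $\ip X\xi$ has exactly one local maximum $x_\xi$ on $S$. If $T(x_\xi)\le3h$ and $t\in(3h,4h)$, its maximum over $\{T\ge t\}$ is therefore attained on $\Gamma_t$. If $T(x_\xi)>3h$ and $t\in(2h,3h)$, the same holds for $\{T\le t\}$, which contains $o$. In either case $m_\xi$ is monotone on an interval of length $h$, with variation at most $2$. So $|m_\xi'(t)|\le4/h$ on a set of good $t$ of measure at least $h/4$. The set $\mathcal P$ of these pairs $(t,\xi)$ has measure at least $\pi h$.

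Let $(t,\xi)\in\mathcal P$, and let $x\in\Gamma_t$ be a point where $m_\xi(t)$ is attained. At $x$ we can write $\xi=\cos\gamma\,\nu+\sin\gamma\,n$. Moving $x$ in both directions along $\nabla T$ shows that $m_\xi'(t)=\cos\gamma/|\nabla T|$. Hence
\begin{equation}\label{gamma}
|\cos\gamma|\le4|\nabla T|/h.
\end{equation}
At a given point of $\Gamma_t$, the angles satisfying \eqref{gamma} have measure $O(\min(1,|\nabla T|/h))$. The Jacobian of the map $(x,\gamma)\mapsto\xi$ is the absolute value of the component along $\xi$ of the curvature vector of the space curve $\Gamma_t$. By \eqref{kg} and \eqref{gamma}, it is at most
\[
|\cos\gamma||k_g|+w\lesssim h^{-2}(w+\mathcal R).
\]
The area formula on each good level, followed by the coarea formula, now gives
\[
h\lesssim\int_{\mathcal G}\big(h^{-3}|\nabla T|^2w+h^{-2}|\nabla T|\mathcal R\big)dA
\lesssim h^{-5}\int_{\mathcal G}(E+|\vt||W|)\,dA+h^{-3}\int_{\mathcal G}\mathcal R\,dA.
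\]
The second inequality is \eqref{w}. Proposition \ref{map}(2) finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{chord}]
If $h\ge\delta$, Propositions \ref{upper} and \ref{lower} give
\[
1\lesssim\Lambda\eps^{1/2}h^{-7}+\Lambda\eps^{1/3}h^{-4}\le\Lambda\big(\eps^{1/30}+\eps^{1/15}\big).
\]
This is false for small $\eps$. Hence $T\le4\delta$, and \eqref{T} yields
\[
r^2\le|X-o|^2+8\delta z+16\delta^2.
\]
Replacing $\Phi$ by $f$ changes $r^2$ by $O(\iota)$, and $\iota\le\delta^2$.
\end{proof}

\section{From chords to an ambient isometry}\label{s5}
In general, an error $\delta$ in mutual distances determines a thin set only up to $\sqrt\delta$; see Alestalo, Trotsenko and V\"ais\"al\"a \cite{ATV}. The factor $\ip{o-x}{n(o)}$ in Theorem \ref{chord} lets us avoid this loss.

\begin{proof}[Proof of Theorem \ref{main}]
By Lemma \ref{reduce} the pair is normalized. Theorem \ref{chord} applies to $f^{-1}$ as well as to $f$. By symmetry, we may assume that $a=a_3(K)\ge a_3(K')$.

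\emph{Step 1: four base points.} Let $H(x)$ be the width of $K$ in the direction $n(x)$, and define $H'$ on $S'$ in the same way. With the origin as in (F2), we have $H\le4\ip Xn$. So
\[
\int_SH\,dA\le12\vol K\lesssim a\area S,
\]
and likewise $\int_{S'}H'\,dA\lesssim a\area S'$. The Jacobian of $\Phi$ is $\asymp1$ on $G$. The sets $S\setminus G$ and $S'\setminus\Phi(G)$ have area $O(\Lambda\iota^2)$, which is negligible compared with $\delta$. In particular $\area S\asymp\area S'$. By Chebyshev's inequality, for any fixed $c>0$ there is $C$ such that the compact set
\[
\mathcal A=\{x\in G:\ H(x)\le Ca,\ H'(\Phi(x))\le Ca\}
\]
has complement of area at most $c\area S$.

Let $x\in\mathcal A$. Apply Theorem \ref{chord} to $f$ at $x$, and to $f^{-1}$ at $\Phi(x)$. Since $d'(\Phi,f)\le\iota\le\delta^2$, we get
\begin{equation}\label{two}
|f(x)-f(y)|^2=|x-y|^2+O(\kappa)\quad\text{for all }y\in S,\qquad \kappa=\delta(a+\delta).
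\end{equation}

The chords of $K$ parallel to the third axis have length at most $6a$. Those with an end outside $\mathcal A$ fill a volume of at most $6ac\area S$. For small $c$, this is at most $\frac12\vol K$. So the convex hull of $\mathcal A$ has volume at least $\frac12\vol K$. A simplex of largest volume with vertices $p_0,\dots,p_3\in\mathcal A$ then has volume $\gtrsim\vol K$. Consequently, all points of $K$ have bounded barycentric coordinates with respect to it.

\emph{Step 2: linear algebra.} Translate so that $p_0=f(p_0)=0$. Let $\ell$ be the linear map with $\ell p_k=f(p_k)$. Polarizing \eqref{two} and taking bounded linear combinations of the $p_k$, we get
\[
|f(y)|^2=|y|^2+O(\kappa),\qquad
\ip{f(y)}{\ell u}=\ip yu+O(\kappa),\qquad
\ip{\ell u}{\ell v}=\ip uv+O(\kappa)
\]
for $y\in S$ and $u,v\in K-K$. In particular,
\begin{equation}\label{affine}
|f(y)-\ell y|^2\lesssim\kappa,\qquad |\ip{f(y)-\ell y}{\ell u}|\lesssim\kappa.
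\end{equation}
Let $C_1$ be a large absolute constant.

If $a\le C_1\delta$, then $\kappa\lesssim\delta^2$ and $|f-\ell|\lesssim\delta$ on $S$. The Gram matrices of $(p_k)$ and $(\ell p_k)$ differ by $O(\delta^2)$, so their square roots differ by $O(\delta)$. By polar decomposition, there is an orthogonal map $g$ with $|\ell p_k-gp_k|\lesssim\delta$. Hence $|f-g|\lesssim\delta$ on $S$.

If $a>C_1\delta$, then $\kappa\lesssim\delta a$. The set $K-K$ contains the ball of radius $a$ about the origin. Therefore
\[
|(\ell^T\ell-I)u|\lesssim\delta\quad\text{for }u\in K-K,\qquad \|\ell^T\ell-I\|\lesssim1/C_1.
\]
For large $C_1$, the map $\ell$ has a bounded inverse. The second inequality in \eqref{affine} then gives $|f-\ell|\lesssim\kappa/a\lesssim\delta$ on $S$. Write $\ell=gP$ with $g$ orthogonal and $P$ positive definite. Since $P-I=(P+I)^{-1}(\ell^T\ell-I)$, we have $|\ell-g|\lesssim\delta$ on $K$. Again $|f-g|\lesssim\delta$ on $S$.
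\end{proof}

\section{Partial results for the best exponent}\label{s6}
Let $\alpha_*$ be the supremum of the numbers $\alpha$ for which Theorem \ref{main} holds with the bound $C_\alpha D^{1-\alpha}\eps^\alpha$.

\begin{proposition}
$1/15\le\alpha_*\le1/2$.
\end{proposition}
\begin{proof}
The lower bound is Theorem \ref{main}. The upper bound comes from the familiar example of a flat face. Let $K$ be the unit cube, and obtain $K'$ by erecting a regular pyramid of height $t$ on one face. Lift this face vertically to the pyramid and fix the other faces. This map is an $O(t^2)$-isometry, and it increases the Euclidean distance between two opposite face centers by $t$.
\end{proof}

We do not know whether $\alpha_*=1/2$.

\end{document}
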